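\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ee}{\mathrm e}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
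\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Uin}{U_{\rm in}}
\newcommand{\uin}{u_{\rm in}}

\begin{document}

\title[Dissipative solutions for all finite energy data]{Dissipative solutions of the Navier--Stokes and MHD equations for all finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Convex integration; Navier--Stokes equations; MHD equations; dissipative solutions; unconditional uniqueness.}
\subjclass[2020]{35A02, 35D30, 35Q30, 76W05}

\begin{abstract}
We prove that every nonzero divergence-free, mean-free datum in $L^2$ is the initial value of infinitely many weak solutions with continuous and strictly decreasing energy. This holds for the Navier--Stokes equations on $\T^d$, $d\ge2$, and for the MHD equations on $\T^d$, $d\ge3$. Cheskidov, Zeng and Zhang had obtained such solutions for $d=3$ and data in $H^{1/2}$. In fact, one can prescribe any continuous energy profile that starts at the initial energy and stays above the upper envelope of the energy of a Leray--Hopf solution. This threshold is sharp: a weak solution whose energy never exceeds that of the strong solution coincides with it. In dimension two it follows that uniqueness fails in the critical class $C([0,T];L^2(\T^2))$, for every datum. The two-dimensional building block is the flow generated by a point stress that moves along a Weierstrass path.
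\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

An incompressible fluid of viscosity $\nu>0$ on the torus $\T^d=(\R/2\pi\Z)^d$ is governed by the Navier--Stokes equations (NSE)
\begin{equation}\label{NSE}
\p_tu-\nu\Delta u+\div(u\otimes u)+\nabla p=0,\qquad \div u=0 .
\end{equation}
Let $H$ be the space of divergence-free $L^2$ fields with zero mean. A \emph{weak solution} is a distributional solution that belongs to $C_w([0,\infty);H)$, and its \emph{energy} is $\|u(t)\|_2^2$.

Leray \cite{Leray} and Hopf \cite{Hopf} constructed, for each datum in $H$, a weak solution satisfying the energy inequality from almost every starting time. For $d\ge3$ this does not by itself make the energy continuous or monotone. Cheskidov, Zeng and Zhang \cite{CZZ25} singled out these two properties.

\begin{definition}[Dissipative solution]
A weak solution is dissipative if its energy is continuous and non-increasing on $[0,\infty)$.
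\end{definition}

They showed that a nonzero datum in $H^{1/2}(\T^3)$, or more generally one that admits a local smooth solution, has infinitely many dissipative solutions. Their solutions follow the smooth one for a short time before leaving it. For a general datum in $L^2$ they obtained continuity of the energy, but not monotonicity. Our first theorem removes the regularity assumption and holds in every dimension.

\begin{theorem}[Dissipative solutions to NSE]\label{thm:NSE}
Let $d\ge2$ and $\uin\in H$. Let $e\in C([0,\infty))$ satisfy
\begin{equation}\label{eq:profile}
e(0)=\|\uin\|_2^2,\qquad e(t)>\exp(-2\nu t)\|\uin\|_2^2\quad\text{for }t>0 .
\end{equation}
Then \eqref{NSE} has infinitely many weak solutions $u\in C([0,\infty);H)$ with datum $\uin$ and energy $e$, any two of which differ at every $t>0$. In particular, every nonzero datum in $H$ has infinitely many dissipative solutions with strictly decreasing energy.
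\end{theorem}

For the last assertion take $e(t)=\exp(-\nu t)\|\uin\|_2^2$. The zero datum has only the zero dissipative solution, but the first assertion applies to it too. For $d=2$ the theorem is new even without monotonicity.

\begin{corollary}[Non-uniqueness in the critical class]\label{cor:2D}
For every $\uin\in H$ and $T>0$, the two-dimensional NSE have infinitely many weak solutions in $C([0,T];L^2(\T^2))$ with datum $\uin$.
\end{corollary}

We also treat the magnetohydrodynamic (MHD) system
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\p_tu-\nu_1\Delta u+\div(u\otimes u-B\otimes B)+\nabla p=0,\\
&\p_tB-\nu_2\Delta B+\div(B\otimes u-u\otimes B)=0,\qquad \div u=\div B=0,
\end{aligned}\right.
\end{equation}
with $\nu_1,\nu_2>0$. Here we write $U=(u,B)$ and $\nu=\min\{\nu_1,\nu_2\}$, and $H$ denotes the space of pairs of divergence-free, mean-free $L^2$ fields. The energy is $\|U\|_2^2=\|u\|_2^2+\|B\|_2^2$. Weak and dissipative solutions are defined as before.

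\begin{theorem}[Dissipative solutions to MHD]\label{thm:MHD}
For $d\ge3$, Theorem \ref{thm:NSE} holds for the system \eqref{MHD} and every datum $\Uin\in H$.
\end{theorem}

From now on we consider either \eqref{NSE} with $d\ge2$ and $U=u$, or \eqref{MHD} with $d\ge3$. Both theorems follow from a stronger statement, which says that the energy of a weak solution can be raised at will.

\begin{theorem}[Prescribed energy]\label{thm:flex}
Let $V$ be a weak solution, with $V\in C([0,\infty);H)$ if $d=2$. Let $\Omega\subset(0,\infty)$ be open and nonempty, and let $\ve:\Omega\to(0,\infty)$ be continuous.

$(i)$ Suppose that $e\in C([0,\infty))$ satisfies
\begin{equation}\label{eq:above}
e(t)=\|V(t)\|_2^2\quad\text{for }t\notin\Omega,\qquad e(t)>\limsup_{s\to t}\|V(s)\|_2^2\quad\text{for }t\in\Omega .
\end{equation}
Then there are infinitely many weak solutions $U\in C([0,\infty);H)$, any two of which differ at every $t\in\Omega$, such that
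\[
\|U\|_2^2=e\ \text{ on }[0,\infty),\qquad U=V\ \text{ outside }\Omega,\qquad \|U-V\|_{H^{-1}}\le\ve\ \text{ on }\Omega .
\]

$(ii)$ For MHD, write $V=(v,b)$, and suppose that $e_\pm\in C([0,\infty))$ satisfy \eqref{eq:above} with $v\pm b$ in place of $V$. Then the same conclusion holds with $\|u\pm B\|_2^2=e_\pm$ in place of $\|U\|_2^2=e$. Thus the energy $(e_++e_-)/2$ and the cross helicity $\int u\cdot B=(e_+-e_-)/4$ can be prescribed together.
\end{theorem}

When $V$ is strongly continuous, the choice $\Omega=\{e>\|V\|_2^2\}$ shows that every continuous $e\ge\|V\|_2^2$ with $e(0)=\|V(0)\|_2^2$ is attained. The opposite inequality is rigid.

\begin{theorem}[Weak-strong uniqueness]\label{thm:rigid}
Let $U,V$ be weak solutions on $[0,T]$ with $U(0)=V(0)$. Assume that $\sqrt t\,\|V(t)\|_\infty$ is bounded on $(0,T]$ and tends to $0$ as $t\to0$. If $\|U(t)\|_2\le\|V(t)\|_2$ for all $t\in[0,T]$, then $U=V$ on $[0,T]$.
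\end{theorem}

No bound on $\nabla U$ is assumed. The hypothesis on $V$ holds for Kato's local solution with datum in $L^d$ \cite{Kato}. So it covers all data in $H^{1/2}(\T^3)$ on a short interval, and all data in $L^2(\T^2)$ on every interval. In these cases, among the continuous profiles that start at the initial energy and are comparable with the energy of the strong solution, exactly those that lie above it are attained.

Our last theorem concerns profiles that may cross this threshold. Subsolutions are introduced in Definition \ref{def:sub}; they form a convex set.

\begin{theorem}[General profiles]\label{thm:cross}
Let $\Uin\in H$.

$(i)$ There is a dissipative solution with datum $\Uin$ that vanishes identically after a finite time.

$(ii)$ Let $d\ge3$ and $e\in C([0,\infty))$, with $e(0)=\|\Uin\|_2^2$. The following are equivalent.
\begin{itemize}
\item[(a)] There is a subsolution $(V,M)$ with $V(0)=\Uin$ and $\int\tr M(t)\le e(t)$ for all $t\ge0$.
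\item[(b)] Every continuous $\tilde e$ with $\tilde e(0)=e(0)$ and $\tilde e>e$ on $(0,\infty)$ is the energy of a weak solution with datum $\Uin$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not claim that our solutions satisfy the Leray--Hopf energy inequality. Whether every datum has a Leray--Hopf solution with decreasing energy is posed as an open question in \cite{CZZ25} (see \cite{MT} for a recent preprint on the energy equality), and we do not address it. Nor do we treat the whole space or the two-dimensional MHD system.
\end{remark}

\subsection{Review of related literature}

\subsubsection{Convex integration for the NSE}
The method was brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS09}. Buckmaster and Vicol \cite{BV} used intermittent flows to obtain non-unique solutions in $C_tL^2(\T^3)$ with prescribed energy. Prescribed data were treated in \cite{BCV,BMS}, and continuity at $t=0$ for all $L^2$ data was achieved in \cite{CZZ24}. The work closest to ours is \cite{CZZ25}; its method was adapted to the Euler equations in \cite{CZZ26}. Non-uniqueness in the smaller Leray--Hopf class, for particular data, is the subject of \cite{ABC} with a force and of \cite{HWY,HQSZ} without one.

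\subsubsection{Convex integration for the MHD system}
Leray--Hopf solutions were constructed in \cite{ST}, and non-unique weak solutions in \cite{LZZ}. Miao and Ye \cite{MY} reached the class $C_tL^2$, with control of the energy and the cross helicity, by means of box flows with three length scales. In \cite{CZZ25} their correctors were replaced by a single heat corrector. Our blocks for $d\ge3$ are a variant of these constructions.

\subsubsection{The critical class}
Weak solutions of the NSE are unique in $C([0,T];L^d)$ when $d\ge3$ \cite{FLT,LM}. The case $d=2$ is sometimes quoted as known, for instance in \cite{CL23}, but these theorems do not cover it. The duality argument uses the embedding $H^1\subset L^{2d/(d-2)}$, which fails for $d=2$, and Cheskidov and Hou \cite{CH} list the case $L^2(\R^2)$ as open. On $\T^2$, non-uniqueness was known in $C_tL^p$ for $p<2$ \cite{CL23} and in Besov spaces of negative order \cite{CH}. For $d\ge3$, Fujii \cite{Fujii} proved non-uniqueness in critical Besov spaces slightly larger than $L^d$, with blocks that are spread over many frequency scales.

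\subsubsection{Subsolutions and energy criteria}
For the Euler equations, the passage from subsolutions to solutions with given energy goes back to \cite{DLS10}, and mollification was used to produce smooth subsolutions in \cite{SW}. Theorem \ref{thm:rigid} is a viscous counterpart of the weak-strong uniqueness theorem of Lions \cite{Lions}. It is close in spirit to the variational results for conservative systems in \cite{Brenier,Vorotnikov}.

\subsection{Nonnegative stresses and moving point stresses}

In \cite{CZZ25} the growth of the energy added by convex integration has to be balanced against the decay of an approximate solution, and this is where regularity of the datum is used. We fix the total energy in advance instead. Mollifying a weak solution produces a nonnegative stress, whose trace accounts exactly for the energy removed. The mollification scale may shrink arbitrarily fast as $t\to0$, so every positive margin between $e$ and the energy of $V$ is enough. For $d\ge3$ we then convert a nonnegative stress into oscillations at an energy cost equal to its trace. Possible singular times of $V$ therefore cause no loss.

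The case $d=2$ needs a different block. Intermittent schemes make the viscous error small by arranging $\|\nabla W\|_1\ll\|W\|_2$, which the embedding $W^{1,1}\subset L^2$ forbids in the plane. We use the viscous term instead of discarding it. A point stress of strength $\beta$ drives a Stokes flow of size $\beta/|x|$, which has energy of order $\beta^2$ on each dyadic scale. Seen from a larger scale, the Reynolds stress of the smaller scales is again a point stress. The flow can thus sustain itself if its strength at frequency $r$ obeys
\[
r\beta'(r)=-c\,\beta(r)^2,\qquad c>0 .
\]
Then $\beta$ decays like $1/\log r$, and the energy $\int\beta^2\d r/r$ is finite. Logarithmic singularities of this kind cause non-uniqueness for the critical semilinear heat equation \cite{NS,Terraneo}.

For a point at rest, however, $c=0$: the Reynolds stress of each scale is isotropic and is absorbed by the pressure. We break the isotropy by moving the point back and forth along a line, on all parabolic scales at once. Fast-moving concentrated vortices were used in a different way for the planar Euler equations in \cite{BCK}.

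\medskip
\noindent{\bf Notations.} The measure on $\T^d$ is normalized to have mass one, $\int$ without limits is the integral over $\T^d$, and $\|\cdot\|_p$ is the $L^p(\T^d)$ norm. The time average of a periodic function is $\langle\cdot\rangle$. Matrices carry the Frobenius norm, $(\nabla f)_{ij}=\p_jf_i$, and $(\div A)_i=\p_jA_{ij}$. We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on $d$ and the viscosities.

\section{Convex integration scheme}\label{sec:scheme}

The unknown $U$ takes values in $\R^n$, where $n=d$ for NSE and $n=2d$ for MHD. A \emph{stress} is a field of symmetric $n\times n$ matrices. For NSE set $\bnu=\nu$, $\cN Q=Q$ and $\cS f=\nabla f+\nabla f^T$. For MHD set $\bnu(u,B)=(\nu_1u,\nu_2B)$ and
\[
\cN\begin{pmatrix}Q^{uu}&Q^{uB}\\Q^{Bu}&Q^{BB}\end{pmatrix}=(Q^{uu}-Q^{BB},\,Q^{Bu}-Q^{uB}),\qquad
\cS(f,f')=\begin{pmatrix}\nabla f+\nabla f^T&(\nabla f')^T\\ \nabla f'&0\end{pmatrix}.
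\]
Differential operators act on each member of a pair. Let $\P$ be the orthogonal projection onto $H$, and put
\[
L=\p_t-\bnu\Delta,\qquad \cD=\P\div\cN,\qquad \cR=\cS\Delta^{-1}\P .
\]
Both systems then read $LU+\cD(U\otimes U)=0$. Direct computation gives
\begin{equation}\label{eq:alg}
\cD\cS=\P\Delta,\qquad \cD\cR=\P,\qquad \cD(\rho\,\Id)=0\quad\text{for every scalar function }\rho .
\end{equation}

The quantity to be prescribed is a linear map $\cE=(\cE_1,\dots,\cE_m)$ on stresses. It is either $\cE(Q)=\int\tr Q$, with $m=1$, or, for MHD, the pair $\cE_\pm(Q)=\int\tr(Q^{uu}+Q^{BB}\pm2Q^{uB})$, with $m=2$. We abbreviate $\cE[U]=\cE(U\otimes U)$, and understand inequalities in $\R^m$ componentwise. In both cases
\begin{equation}\label{eq:E}
Q\ge0\quad\Longrightarrow\quad\cE(Q)\ge0\quad\text{and}\quad\|Q\|_1\le\int\tr Q\le\sum_i\cE_i(Q).
\end{equation}
There are also constant matrices $J_i\ge0$ with $\cE_j(J_i)=\delta_{ij}$, namely $\Id/n$ or $\frac1{4d}\left(\begin{smallmatrix}\Id&\pm\Id\\\pm\Id&\Id\end{smallmatrix}\right)$.

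\begin{definition}\label{def:sub}
A subsolution is a pair $(V,M)$, where $V\in C_w([0,\infty);H)$ and $M$ is a locally bounded, weak-$*$ measurable map from $[0,\infty)$ to the symmetric matrix-valued measures on $\T^d$, such that
\[
LV+\cD M=0\ \text{ in distributions},\qquad M(t)\ge V(t)\otimes V(t)\ \text{ for all }t\ge0 .
\]
We put $\overline\cE(t)=\inf_{\tau>0}\sup_{|s-t|<\tau}\cE(M(s))$. This function is upper semicontinuous.
\end{definition}

Throughout, $K\ge1$ is the constant of Proposition \ref{prop:block} below. It is absolute if $d=2$, and $K=1$ if $d\ge3$.

For an open set $\Omega\subset(0,\infty)$, let $\cP$ be the set of smooth positive functions on $\Omega$. Every positive lower semicontinuous function on $\Omega$ dominates an element of $\cP$. So finitely many conditions $A\delta<A'$, with $A$ locally bounded and $A'$ positive and continuous, can always be met by some $\delta\in\cP$. This is what we mean by taking $\delta$ small.

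All the existence results will be derived from the following theorem.

\begin{theorem}\label{thm:h}
Let $(V,M)$ be a subsolution, with $V\in C([0,\infty);H)$ if $d=2$. Let $\Omega\subset(0,\infty)$ be open, and let $e\in C([0,\infty);\R^m)$ satisfy
\begin{align}
&M(t)=V(t)\otimes V(t)\ \text{ and }\ e(t)=\cE[V(t)]&&\text{for }t\notin\Omega,\label{eq:h1}\\
&e(t)>K\overline\cE(t)-(K-1)\cE[V(t)]&&\text{for }t\in\Omega .\label{eq:h2}
\end{align}
Then for every $\ve\in\cP$ there is a weak solution $U\in C([0,\infty);H)$ with $\cE[U]=e$ on $[0,\infty)$, $U=V$ outside $\Omega$, and $\|U-V\|_{H^{-1}}\le\ve$ on $\Omega$.
\end{theorem}

In the rest of this section we assume the hypotheses of Theorem \ref{thm:h}. We work with smooth solutions $(U_q,Q_q)$ on $\Omega\times\T^d$ of the relaxed system
\begin{equation}\label{eq:relaxed}
LU_q+\cD(U_q\otimes U_q+Q_q)=0,\qquad U_q(t)\in H,\qquad Q_q\ge0 .
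\end{equation}
Such a pair is called \emph{admissible} if the energy gap $g_q:=e-\cE[U_q]$ satisfies $K\cE(Q_q)<g_q$ on $\Omega$.

A smooth stress $R$ can be made nonnegative at little cost. For $\delta\in\cP$, the smooth stress $R^\delta:=R+(|R|^2+\delta^2)^{1/2}\Id$ satisfies
\begin{equation}\label{eq:plus}
R^\delta\ge0,\qquad\cD R^\delta=\cD R,\qquad\|R^\delta\|_1\lesssim\|R\|_1+\delta .
\end{equation}

\subsection{Initialization}

\begin{lemma}\label{lem:init}
For every $\ve\in\cP$ there is an admissible pair $(U_0,Q_0)$ with $\|U_0-V\|_{H^{-1}}\le\ve$ on $\Omega$.
\end{lemma}

\begin{proof}
The function $e_*=K^{-1}(e+(K-1)\cE[V])$ is continuous, because $K=1$ or $V$ is strongly continuous. By \eqref{eq:h2} there is $\gamma\in\cP$ with $\overline\cE\le e_*-2\gamma$.

Let $\{\chi_j\}_{j\ge1}$ be a locally finite smooth partition of unity on $\Omega$, with compact supports $I_j$. Let $(V_j,M_j)$ be the mollification of $(V,M)$ by a nonnegative space-time kernel at a small scale $\ell_j$. Near $I_j$ we have $LV_j+\cD M_j=0$, and $M_j\ge V_j\otimes V_j$ by Jensen's inequality. Fix $\delta\in\cP$ with $\delta\le1$. Since $V\in C([0,\infty);H^{-1})$, we can take $\ell_j$ so small that
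\[
\cE(M_j)\le e_*-\gamma,\qquad(1+\sup|\chi_j'|)\,\|V_j-V\|_{H^{-1}}\le2^{-j}\delta\qquad\text{on }I_j .
\]
If $d=2$ we require the second bound in $L^2$ as well. Set
\[
U_0=\sum_j\chi_jV_j,\qquad M_0=\sum_j\chi_jM_j,\qquad F=\sum_j\chi_j'V_j=\sum_j\chi_j'(V_j-V).
\]
Then $LU_0+\cD M_0=F$, and $M_0\ge U_0\otimes U_0$ by convexity. Moreover,
\[
\cE(M_0)\le e_*-\gamma,\qquad\|U_0-V\|_{H^{-1}}+\|F\|_{H^{-1}}\le\delta,\qquad(K-1)\,|\cE[U_0]-\cE[V]|\lesssim(1+\|V\|_2)\delta .
\]
Put $Q_0=M_0-U_0\otimes U_0+(-\cR F)^\delta$. By \eqref{eq:alg} and \eqref{eq:plus}, the pair $(U_0,Q_0)$ solves \eqref{eq:relaxed}. Since $\|\cR F\|_1\lesssim\|F\|_{H^{-1}}$,
\[
\cE[U_0]+K\cE(Q_0)\le K\cE(M_0)-(K-1)\cE[U_0]+C\delta\le e-K\gamma+C(1+\|V\|_2)\delta .
\]
It remains to take $\delta$ small.
\end{proof}

\subsection{Main iteration}

The following proposition is proved in Sections \ref{sec:blocks} and \ref{sec:pert}.

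\begin{proposition}[Removal of a nonnegative stress]\label{prop:pert}
Let $Q\ge0$ be a smooth stress on $\Omega\times\T^d$, and let $\delta\in\cP$. There are a smooth field $w$, with $w(t)\in H$, and a smooth stress $E$ such that, on $\Omega$,
\begin{gather*}
Lw+\cD(w\otimes w+E)=\cD Q,\qquad\|w\|_1+\|E\|_1\le\delta,\\
K^{-1}\cE(Q)-\delta\le\cE[w]\le K\cE(Q)+\delta .
\end{gather*}
\end{proposition}

\begin{proposition}[Main iteration]\label{prop:iter}
Let $(U_q,Q_q)$ be admissible, and let $\ve_q\in\cP$. There is an admissible pair $(U_{q+1},Q_{q+1})$ such that, on $\Omega$,
\[
g_{q+1}\le\Big(1-\frac1{4K^2}\Big)g_q,\qquad\|U_{q+1}-U_q\|_2^2\le2\sum_ig_{q,i},\qquad\|U_{q+1}-U_q\|_{H^{-1}}\le\ve_q .
\]
\end{proposition}

\begin{proof}
By admissibility there are smooth functions $c_i$ on $\Omega$ with
\[
\max\Big\{0,\frac{g_{q,i}}{2K}-\cE_i(Q_q)\Big\}<c_i<\frac{g_{q,i}}K-\cE_i(Q_q).
\]
The stress $Q=Q_q+\sum_ic_iJ_i\ge0$ satisfies $\cD Q=\cD Q_q$ and $g_q/2<K\cE(Q)<g_q$. Apply Proposition \ref{prop:pert} to $Q$, and set
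\[
U_{q+1}=U_q+w,\qquad Q_{q+1}=(E-U_q\otimes w-w\otimes U_q)^\delta .
\]
This pair solves \eqref{eq:relaxed}. With $\delta'=(1+\|U_q\|_\infty)\delta$ we have $\cE(Q_{q+1})\lesssim\delta'$ and $g_{q+1}=g_q-\cE[w]+O(\delta')$. Hence
\[
g_q-K\cE(Q)-C\delta'\le g_{q+1}\le\Big(1-\frac1{2K^2}\Big)g_q+C\delta' .
\]
The functions $g_q-K\cE(Q)$ and $g_q$ are positive and continuous. So for small $\delta$ the new pair is admissible and the first estimate holds. The second follows from $\cE[w]\le g_q+\delta$ and \eqref{eq:E}. The third follows from the second, the bound $\|w\|_1\le\delta$, and Lemma \ref{lem:std}(d).
\end{proof}

\section{Velocity and magnetic building blocks}\label{sec:blocks}

A building block is a small time-periodic field that solves the equations up to a stress much smaller than its energy.

\begin{proposition}\label{prop:block}
There is $K\ge1$, with $K=1$ if $d\ge3$, such that the following holds for every $z\in\Q^n\setminus\{0\}$. For all small $\theta>0$ there are a smooth field $W$ on $\R\times\T^d$ with $W(t)\in H$, a smooth stress $E$, and a number $\rho$, with these properties. The pair $(W,E)$ is periodic in time, with period bounded independently of $\theta$, and
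\begin{equation}\label{eq:cell}
LW+\cD(W\otimes W+E)=0 .
\end{equation}
As $\theta\to0$, uniformly in $t$,
\begin{gather}
\theta^{-2}\|E\|_1=o(1),\qquad\theta^{-2}\Big\langle\int W\otimes W\Big\rangle=z\otimes z+\rho\,\Id+o(1),\label{eq:cell1}\\
K^{-1}\cE[z]-o(1)\le\theta^{-2}\cE[W]\le K\cE[z]+o(1).\label{eq:cell2}
\end{gather}
\end{proposition}

\subsection{Travelling boxes in dimension \texorpdfstring{$d\ge3$}{d>=3}}

In this subsection constants may depend on $z$. The vector $z$ consists of at most two vectors of $\Q^d$. We can therefore choose pairwise orthogonal $k_1,k_2,k_3\in\Z^d\setminus\{0\}$ such that these vectors lie in the span of $k_1,k_2$. The map $x\mapsto(k_1\cdot x,k_2\cdot x,k_3\cdot x)$ from $\T^d$ to $\T^3$ preserves measure.

Fix $\zeta\in C_c^\infty(-1,1)$ such that $\varphi=\zeta''$ satisfies $\int_\R\varphi^2=2\pi$. Let $\varphi_r$ and $\zeta_r$ be the $2\pi$-periodizations of $r^{-1/2}\varphi(\cdot/r)$ and $r^{3/2}\zeta(\cdot/r)$. Choose
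\[
r_1=\theta^{12},\qquad r_2=\theta^6,\qquad r_3=\theta^{14},\qquad\mu=(r_1r_2r_3)^{-1/2}=\theta^{-16},
\]
and define
\begin{align*}
\phi&=\varphi_{r_1}(k_1\cdot x-\mu t)\,\varphi_{r_2}(k_2\cdot x)\,\varphi_{r_3}(k_3\cdot x),\\
\Phi&=|k_3|^{-2}\varphi_{r_1}(k_1\cdot x-\mu t)\,\varphi_{r_2}(k_2\cdot x)\,\zeta_{r_3}(k_3\cdot x).
\end{align*}
Then $\int\phi^2=1$, and $\phi$ is the second derivative of $\Phi$ in the direction $k_3/|k_3|$. We have $\|\Phi\|_2\lesssim r_3^2$ and $\|\Phi\|_1\lesssim r_3^2/\mu$. In these bounds each derivative along $k_i$ costs a factor $r_i^{-1}$, and a time derivative costs $\mu/r_1$.

The principal part of the block is
\[
W^{p}=\P\Delta(\Phi z)=z\Delta\Phi-\nabla\div(\Phi z).
\]
Each term of $W^p-\phi z$ is a second derivative of $\Phi$ with at least one derivative along $k_1$ or $k_2$. Also $LW^p=\cD\cS L(\Phi z)$ by \eqref{eq:alg}. We obtain
\begin{equation}\label{eq:3Dlin}
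\|W^p-\phi z\|_2\lesssim\frac{r_3}{r_1}=\theta^2,\qquad
\|\cS L(\Phi z)\|_1\lesssim\|\nabla\p_t\Phi\|_1+\|\nabla^3\Phi\|_1\lesssim\frac{r_3}{r_1}+\frac1{\mu r_3}=2\theta^2 .
\end{equation}

The heat corrector $Y$ is the time-periodic, mean-free solution of $LY=\cD(\phi^2z\otimes z)$. To estimate it, expand
\[
\phi^2=\sum_{j\in\Z^3}c^{(1)}_{j_1}c^{(2)}_{j_2}c^{(3)}_{j_3}\,\ee^{i(k(j)\cdot x-j_1\mu t)},\qquad k(j)=j_1k_1+j_2k_2+j_3k_3,
\]
where $|c^{(i)}_l|\lesssim(1+r_i|l|)^{-2}$. By the choice of the $k_i$, we have $|\cN(z\otimes z)k(j)|\lesssim|j_1|+|j_2|$. Therefore
\[
\|Y\|_2^2\lesssim\sum_{j\ne0}\big|c^{(1)}_{j_1}c^{(2)}_{j_2}c^{(3)}_{j_3}\big|^2\frac{j_1^2+j_2^2}{\mu^2j_1^2+|j|^4}.
\]
If $j_1\ne0$, the fraction is at most $\mu^{-2}(1+j_2^2/j_1^2)$. These terms contribute at most
\[
C\mu^{-2}r_3^{-1}\big(r_1^{-1}r_2^{-1}+r_2^{-3}\big)=2C .
\]
If $j_1=0$, we sum first in $j_3$. These terms contribute at most $C\sum_{j_2\ne0}|c^{(2)}_{j_2}|^2|j_2|^{-1}\lesssim\log(1/r_2)$. Hence $\|Y\|_2\lesssim|\log\theta|^{1/2}$.

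Finally, put
\[
W=\theta W^p-\theta^2Y,\qquad E=\theta^2\phi^2z\otimes z-W\otimes W-\theta\,\cS L(\Phi z).
\]
Then \eqref{eq:cell} holds. By \eqref{eq:3Dlin} and the bound for $Y$,
\[
\|W-\theta\phi z\|_2\lesssim\theta^2|\log\theta|^{1/2},\qquad\|E\|_1\lesssim\theta^3|\log\theta|^{1/2}.
\]
In particular, $\theta^{-2}\int W\otimes W\to z\otimes z$ uniformly in $t$. This proves Proposition \ref{prop:block} for $d\ge3$, with $K=1$ and $\rho=0$.

\subsection{Moving point stresses in dimension two}

If $(W,E)$ is a block for viscosity $1$ and the vector $z/\nu$, then $(\nu W(\nu t,x),\nu^2E(\nu t,x))$ is a block for viscosity $\nu$ and the vector $z$. So we take $\nu=1$ and allow any $z\in\R^2\setminus\{0\}$. Put
\[
\xi=z/|z|,\qquad\epsilon=\theta^2|z|^2 .
\]
All constants in this subsection are absolute. We write $A\equiv A'$ if two matrices differ by a complex multiple of $\Id$. The projection onto $l^\perp$ is $P_l$, and $\pi_r$ is the probability measure $r^2\ee^{-r^2s}\d s$ on $(0,\infty)$.

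\subsubsection{The path}
For a constant $\kappa\in(0,1)$ let
\[
X(t)=\kappa\,y(t)\,\xi,\qquad y(t)=\sum_{j\ge0}2^{-j}\sin(4^jt).
\]
The function $y$ is $2\pi$-periodic, and
\begin{equation}\label{eq:holder}
|y(t)-y(t')|\le\sum_j2^{-j}\min\{2,4^j|t-t'|\}\lesssim|t-t'|^{1/2}.
\end{equation}
For $l\in\R^2$ with $|l|\ge1$, define
\[
b(l)=\frac{l\cdot\xi}{|l|^2}P_l\xi,\qquad G(t,l)=\int_0^\infty\ee^{il\cdot(X(t)-X(t-s))}\d\pi_{|l|}(s),\qquad\overline G(l)=\big\langle|G(\cdot,l)|^2\big\rangle .
\]

\begin{lemma}\label{lem:path}
The constant $\kappa$ can be fixed so that the following hold.
\begin{itemize}
\item[(i)] $\frac12\le|G|^2\le1$ and $|\nabla_lG|\lesssim|l|^{-1}$.
\item[(ii)] There are constants $c_1,c_2>0$ and a continuous function $c:[1,\infty)\to[c_1,c_2]$ such that
\[
\int_{\mathbb S^1}b(\omega)\otimes b(\omega)\,\overline G(r\omega)\d\omega\equiv c(r)\,\xi\otimes\xi .
\]
\item[(iii)] For $1\le|k|\le|l|$ and all $t$,
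\[
\Big|\int_0^\infty\ee^{-ik\cdot X(t-s)}\big(|G(t-s,l)|^2-\overline G(l)\big)\d\pi_{|k|}(s)\Big|\lesssim\Big(\frac{|k|}{|l|}\Big)^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Clearly $|G|\le1$. Differentiating under the integral and using \eqref{eq:holder}, we get
\[
|\nabla_lG|\lesssim\int_0^\infty\big(|l|+|l|^3s+|l|^2s^{1/2}\big)\ee^{-|l|^2s}\d s\lesssim|l|^{-1}.
\]
Write $l=r\omega$ with $\omega=\xi\cos\vartheta+\xi^\perp\sin\vartheta$, and put $\delta y=y(t-s)-y(t-s')$. By \eqref{eq:holder}, the integrals of $(r\,\delta y)^2$ and $(r\,\delta y)^4$ against $\pi_r\times\pi_r$ are bounded. Therefore
\begin{equation}\label{eq:Gexp}
|G(t,l)|^2=\iint\cos(\kappa r\,\delta y\cos\vartheta)\d\pi_r\d\pi_r=1-\frac{\kappa^2\cos^2\vartheta}2\iint(r\,\delta y)^2\d\pi_r\d\pi_r+O(\kappa^4).
\end{equation}
This is at least $\frac12$ when $\kappa$ is small.

(ii) We have
\[
\langle(\delta y)^2\rangle=\sum_{j\ge0}4^{-j}\big(1-\cos(4^j(s-s'))\big),\qquad\iint\cos(4^j(s-s'))\d\pi_r\d\pi_r=\frac{r^4}{r^4+16^j}.
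\]
Averaging \eqref{eq:Gexp} in time gives
\[
\overline G(r\omega)=1-\frac{\kappa^2}2D(r)\cos^2\vartheta+O(\kappa^4),\qquad D(r)=\sum_{j\ge0}\frac{4^jr^2}{r^4+16^j}.
\]
The function $D$ is bounded. Also $D\ge4/17$ on $[1,\infty)$, as the term with $r\le2^j<2r$ shows.

Next, $b(\omega)=\cos\vartheta\sin\vartheta\,(\xi\sin\vartheta-\xi^\perp\cos\vartheta)$, and $\overline G(r\omega)$ is even in $\vartheta$ by the first equality in \eqref{eq:Gexp}. So the matrix in (ii) is diagonal in the basis $(\xi,\xi^\perp)$. The difference of its diagonal entries is
\[
c(r)=-\frac14\int_0^{2\pi}\sin^2(2\vartheta)\cos(2\vartheta)\,\overline G(r\omega)\d\vartheta=\frac{\pi}{64}\kappa^2D(r)+O(\kappa^4).
\]
We now fix $\kappa$ small enough, and (ii) follows.

(iii) Choose $N=2^{j_0}$, $j_0\ge0$, with $\sqrt{|k||l|}\le N<2\sqrt{|k||l|}$. Let $X^\sharp$ be the part of $X$ with $j\ge j_0$, and let $G^\sharp$ be defined like $G$ with $X^\sharp$ in place of $X$. The Lipschitz constant of $X-X^\sharp$ is at most $N$. Hence
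\[
|G-G^\sharp|\le|l|N\int_0^\infty s\d\pi_{|l|}(s)=N/|l| .
\]
It follows that $|G(\cdot,l)|^2-\overline G(l)=f+O(N/|l|)$, where $f=|G^\sharp|^2-\langle|G^\sharp|^2\rangle$ is bounded by $1$, has mean zero, and has period $\tau=2\pi N^{-2}$.

Note that $|k|^2\tau\le2\pi$. By \eqref{eq:holder}, the oscillation of $s\mapsto|k|^2\ee^{-|k|^2s}\ee^{-ik\cdot X(t-s)}$ on $[j\tau,(j+1)\tau]$ is at most $C|k|^2\ee^{-|k|^2j\tau}\,|k|/N$. Since $f(t-\cdot)$ has integral zero over each such interval, the contribution of $f$ is at most
\[
C\frac{|k|}N\sum_{j\ge0}|k|^2\tau\,\ee^{-|k|^2j\tau}\lesssim\frac{|k|}N .
\]
Both $N/|l|$ and $|k|/N$ are $O((|k|/|l|)^{1/2})$.
\end{proof}

\subsubsection{The principal part}
Let $\epsilon\le1/(2c_2)$. For $r\ge1$ define
\[
\beta(r)=\Big(\frac1\epsilon+\int_1^rc(s)\frac{\d s}s\Big)^{-1},\qquad\text{so that}\quad\beta(1)=\epsilon,\quad r\beta'=-c\beta^2 .
\]
The function $\beta$ decreases to $0$, while $\sqrt r\,\beta(r)$ is non-decreasing. Fix $\Lambda\ge2$ with $\beta(\Lambda)\le\epsilon^2$. Fix also a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\beta_\Lambda(r)=\beta(r)\psi(r/\Lambda)$. Then
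\begin{equation}\label{eq:riccati}
\int_r^\infty c\,\beta_\Lambda^2\frac{\d s}s=\big(\beta(r)-\beta(\Lambda)\big)\psi(r/\Lambda)+O(\beta(r)^2),\qquad r\ge1 .
\end{equation}
Indeed, for $r\le\Lambda$ the integral over $[r,\Lambda]$ equals $\beta(r)-\beta(\Lambda)$, and the remainder is $O(\beta(\Lambda)^2)$. For $\Lambda<r\le2\Lambda$ both sides are $O(\beta(r)^2)$. For $r>2\Lambda$ the integral and $\psi(r/\Lambda)$ vanish.

We introduce the moving stresses
\[
S=\sum_{k\ne0}\beta_\Lambda(|k|)\,\ee^{ik\cdot(x-X(t))}\,\xi\otimes\xi,\qquad
E^\flat=\beta(\Lambda)\sum_{k\in\Z^2}\psi(|k|/\Lambda)\,\ee^{ik\cdot(x-X(t))}\,\xi\otimes\xi .
\]
By Poisson summation, $\|E^\flat\|_1\lesssim\beta(\Lambda)\le\epsilon^2$. Let $W^p$ be the time-periodic, mean-free solution of $LW^p+\cD S=0$. Duhamel's formula gives
\[
W^p=\sum_{k\ne0}h(t,k)\,\ee^{ik\cdot(x-X(t))},\qquad h(t,l)=-i\beta_\Lambda(|l|)\,b(l)\,G(t,l).
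\]
We set $h(t,0)=0$. For $|l|\ge1$, Lemma \ref{lem:path}(i) and $|r\beta'|\le\beta$ give
\begin{equation}\label{eq:h}
|h|+|l||\nabla_lh|\lesssim\frac{\beta(|l|)}{|l|},\qquad h(t,l)\otimes h(t,-l)=\beta_\Lambda(|l|)^2\,b(l)\otimes b(l)\,|G(t,l)|^2 .
\end{equation}

Apply Lemma \ref{lem:lattice} to the function $\beta_\Lambda^2\,b\otimes b\,\overline G$, and use Lemma \ref{lem:path}(ii) and \eqref{eq:riccati}. For $r\ge1$ this yields
\begin{equation}\label{eq:tail}
\sum_{|l|>2r}\beta_\Lambda(|l|)^2\,b(l)\otimes b(l)\,\overline G(l)\equiv\big(\beta(r)-\beta(\Lambda)\big)\psi(r/\Lambda)\,\xi\otimes\xi+O(\beta(r)^2).
\end{equation}
The terms with $|l|\le2$ are $O(\epsilon^2)$, so the case $r=1$ gives
\begin{equation}\label{eq:mean}
\Big\langle\int W^p\otimes W^p\Big\rangle\equiv\epsilon\,\xi\otimes\xi+O(\epsilon^2).
\end{equation}
In the same way,
\[
\sum_{l\ne0}\beta_\Lambda(|l|)^2|b(l)|^2=\frac\pi4\int_1^\infty\beta_\Lambda^2\frac{\d r}r+O(\epsilon^2),\qquad\int_1^\infty c\,\beta_\Lambda^2\frac{\d r}r=\epsilon+O(\epsilon^2).
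\]
Since $c_1\le c\le c_2$ and $\frac12\le|G|^2\le1$, there is an absolute constant $K$ such that, for small $\epsilon$,
\begin{equation}\label{eq:2Denergy}
K^{-1}\epsilon\le\|W^p(t)\|_2^2\le K\epsilon\qquad\text{for all }t .
\end{equation}

\subsubsection{The heat corrector}
The next lemma says that the Reynolds stress of $W^p$ reproduces the stress $S$ that drives it, up to acceptable errors.

\begin{lemma}\label{lem:corr}
Let $F=W^p\otimes W^p+E^\flat-S$, and let $Y$ be the time-periodic, mean-free solution of $LY+\cD F=0$. Then $\|Y(t)\|_2\lesssim\epsilon^{3/2}$ for all $t$.
\end{lemma}

\begin{proof}
Fix $k\in\Z^2\setminus\{0\}$. The $k$-th Fourier coefficient of $W^p\otimes W^p$ is
\[
\ee^{-ik\cdot X(t)}\sum_lh(t,l)\otimes h(t,k-l).
\]
Consider first $|l|\le2|k|$. Since $\sqrt r\,\beta(r)$ is non-decreasing, $\beta(r)\lesssim\beta(|k|)(|k|/r)^{1/2}$ for $1\le r\le3|k|$. By \eqref{eq:h}, these terms contribute at most
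\[
C\beta(|k|)^2|k|\sum_{0<|l|\le2|k|,\ l\ne k}|l|^{-3/2}|k-l|^{-3/2}\lesssim\beta(|k|)^2 .
\]
For $|l|>2|k|$ we replace $h(t,k-l)$ by $h(t,-l)$. The segment between the two arguments stays at distance at least $|l|/2\ge|k|$ from the origin. By \eqref{eq:h}, the total error is at most
\[
C\beta(|k|)^2|k|\sum_{|l|>2|k|}|l|^{-3}\lesssim\beta(|k|)^2 .
\]
Now use \eqref{eq:tail} with $r=|k|$. Its main term cancels the coefficient of $E^\flat-S$, and we are left with
\[
\widehat F(t,k)\equiv\ee^{-ik\cdot X(t)}\sum_{|l|>2|k|}\beta_\Lambda(|l|)^2\,b(l)\otimes b(l)\big(|G(t,l)|^2-\overline G(l)\big)+O(\beta(|k|)^2).
\]

By Duhamel's formula,
\[
\widehat Y(t,k)=-i|k|^{-2}\int_0^\infty P_k\widehat F(t-s,k)\,k\d\pi_{|k|}(s).
\]
Multiples of $\Id$ do not contribute, because $P_kk=0$. Lemma \ref{lem:path}(iii) therefore gives
\[
|\widehat Y(t,k)|\lesssim\frac{\beta(|k|)^2}{|k|}\Big(1+\sum_{|l|>2|k|}\frac1{|l|^2}\Big(\frac{|k|}{|l|}\Big)^{1/2}\Big)\lesssim\frac{\beta(|k|)^2}{|k|}.
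\]
Finally, $\int_1^\infty\beta^2\d r/r\le\epsilon/c_1$, and so
\[
\|Y(t)\|_2^2\lesssim\epsilon^2\sum_{k\ne0}\frac{\beta(|k|)^2}{|k|^2}\lesssim\epsilon^2\Big(\epsilon^2+\int_1^\infty\beta^2\frac{\d r}r\Big)\lesssim\epsilon^3 .\qedhere
\]
\end{proof}

Put $W=W^p+Y$, $M=W^p\otimes W^p+E^\flat$ and $E=M-W\otimes W$. Then $LW+\cD M=0$, which is \eqref{eq:cell}. By \eqref{eq:2Denergy} and Lemma \ref{lem:corr},
\[
\|W\otimes W-W^p\otimes W^p\|_1\lesssim\epsilon^2,\qquad\|E\|_1\lesssim\epsilon^2 .
\]
Since $\epsilon\,\xi\otimes\xi=\theta^2z\otimes z$, the estimates \eqref{eq:cell1} and \eqref{eq:cell2} follow from \eqref{eq:mean} and \eqref{eq:2Denergy}.

It remains to arrange smoothness in time. The fields $W$ and $M$ are trigonometric polynomials in $x$, with continuous $2\pi$-periodic coefficients. Mollifying both in time preserves the linear equation $LW+\cD M=0$, and changes them by an arbitrarily small amount in the uniform norm. We then redefine $E=M-W\otimes W$. This completes the proof of Proposition \ref{prop:block}.

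\section{Velocity and magnetic perturbations}\label{sec:pert}

We now prove Proposition \ref{prop:pert}. The block equation \eqref{eq:cell} is not homogeneous in $W$, so multiplying a block by an amplitude $a$ creates an error proportional to $a-a^2$. For this reason we cut the stress into thin layers, whose amplitudes are close to indicator functions.

\subsection{Localization of a block}

The temporal corrector in the next proof follows an idea of Cheskidov and Luo \cite{CL22}.

\begin{lemma}\label{lem:loc}
Let $a\in C_c^\infty(\Omega\times\T^d)$ with $0\le a\le1$, and let $I$ be the projection of its support to the time axis. Let $z\in\Q^n\setminus\{0\}$, and let $\delta>0$ be a number. There are a smooth field $w$, with $w(t)\in H$, and a smooth stress $E$, both vanishing for $t\notin I$, such that for all $t$
\begin{gather*}
Lw+\cD(w\otimes w+E)=\cD(a\,z\otimes z),\qquad\|w\|_1\le\delta,\qquad\|E\|_1\le2K|z|^2\int(a-a^2)+\delta,\\
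K^{-1}\cE[az]-\delta\le\cE[w]\le K\cE[az]+\delta .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\sigma$ be a large integer, and let $(W_\theta,E_\theta,\rho)$ be the block of Proposition \ref{prop:block} with $\theta=1/\sigma$. Define
\[
W(t,x)=\sigma W_\theta(\sigma^2t,\sigma x),\qquad M(t,x)=\sigma^2(W_\theta\otimes W_\theta+E_\theta)(\sigma^2t,\sigma x).
\]
Then $LW+\cD M=0$. All limits below are taken as $\sigma\to\infty$, uniformly in $t\in I$. Fix $1<p<d/(d-1)$.

\emph{Step 1: Smallness of the block.} By \eqref{eq:cell1}, \eqref{eq:cell2} and \eqref{eq:E},
\[
\|W\|_2^2\le2K|z|^2+o(1),\qquad\|M-W\otimes W\|_1\to0 .
\]
Since $W_\theta$ is time-periodic and mean-free,
\[
W_\theta(t)=-\int_0^\infty\ee^{s\bnu\Delta}\cD(W_\theta\otimes W_\theta+E_\theta)(t-s)\d s .
\]
Lemma \ref{lem:std}(a) gives $\|W_\theta\|_1=O(\theta^2)$, that is, $\|W\|_1=O(\sigma^{-1})$. By interpolation, $\|W\|_p\to0$.

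Let $\overline M(t)=\int M$. We write the equation as $LW+\div\Sigma=0$, where $\Sigma$ is $\cN(M-\overline M)$ plus the mean-free pressure times the identity. Thus $\Sigma$ is the image of $M$ under a homogeneous multiplier of order zero. By Lemma \ref{lem:std}(b),
\[
\Sigma=\sum_j\p_j\Sigma_j,\qquad\Sigma_j=\p_j\Delta^{-1}\Sigma,\qquad\|\Sigma_j\|_p\lesssim\sigma^{-1}\|M\|_1\to0 .
\]
Finally, put
\[
\Theta(t)=\int_0^t\big(\overline M-z\otimes z-\rho\,\Id\big)\d s .
\]
The integrand is bounded and has period $O(\sigma^{-2})$, and its mean tends to $0$ by \eqref{eq:cell1}. Hence $\Theta\to0$.

\emph{Step 2: The perturbation.} Set
\[
w=\P(aW)-\cD(a\Theta).
\]
We have $\P(aW)-aW=-\nabla\Delta^{-1}(W\cdot\nabla a)-\int aW$, which tends to $0$ in $L^2$ by Lemma \ref{lem:std}(d). Therefore $\|w-aW\|_2\to0$ and $\|w\|_1\to0$. By Lemma \ref{lem:std}(c),
\[
\cE[w]=\cE[W]\int a^2+o(1).
\]
Together with \eqref{eq:cell2}, this gives the bounds for $\cE[w]$.

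\emph{Step 3: The new stress.} Using $\P(a\div\Sigma)=\cD(a(M-\overline M))-\P(\Sigma\nabla a)$ and \eqref{eq:alg}, we compute
\begin{align*}
L\P(aW)&=-\cD(aM)+\cD(a\overline M)+\P\Big(\Sigma\nabla a+W\p_ta+\bnu W\Delta a-2\bnu\sum_j\p_j(W\p_ja)\Big),\\
L\cD(a\Theta)&=\cD(a\overline M)-\cD(a\,z\otimes z)+\cD(\Theta\,\p_ta)-\bnu\Delta\cD(a\Theta).
\end{align*}
Subtracting, we obtain $Lw+\cD(aM)=\cD(a\,z\otimes z)+\P F$, where
\[
F=\Sigma\nabla a+W\p_ta+\bnu W\Delta a-2\bnu\sum_j\p_j(W\p_ja)-\cD(\Theta\,\p_ta)+\bnu\Delta\cD(a\Theta).
\]
So the required equation holds with $E=aM-w\otimes w-\cR F$.

By Step 1 and the product rule, $F=F_0+\sum_j\p_jF_j$ with $F_0,\dots,F_d\to0$ in $L^p$. Lemma \ref{lem:std}(b) gives $\|\cR F\|_1\to0$. Moreover, $aM-w\otimes w=(a-a^2)W\otimes W+o(1)$ in $L^1$. By Lemma \ref{lem:std}(c),
\[
\|E\|_1\le\|W\|_2^2\int(a-a^2)+o(1).
\]
It remains to take $\sigma$ large.
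\end{proof}

\subsection{Decomposition of the stress}

\begin{lemma}\label{lem:dec}
Let $Q\ge0$ be a smooth stress on $\Omega\times\T^d$, and let $\delta\in\cP$. There are at most countably many vectors $z_j\in\Q^n\setminus\{0\}$ and functions $a_j\in C_c^\infty(\Omega\times\T^d)$, with $0\le a_j\le1$ and locally finite supports, such that, pointwise,
\[
\Big|Q-\sum_ja_j\,z_j\otimes z_j\Big|+\sum_j(a_j-a_j^2)|z_j|^2\le\delta .
\]
\end{lemma}

\begin{proof}
By the spectral theorem and the density of $\Q^n$, every point has a neighborhood on which $Q$ is within $\delta/2$ of a fixed finite sum of matrices $z\otimes z$ with $z\in\Q^n\setminus\{0\}$. A partition of unity then gives
\[
\Big|Q-\sum_{i\ge1}\gamma_i\,z_i\otimes z_i\Big|\le\delta/2,
\]
where the $\gamma_i\in C_c^\infty(\Omega\times\T^d)$ take values in $[0,1]$ and have locally finite supports.

Let $\eta$ be a smooth non-decreasing function that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For an integer $N_i$, put $a_{i,l}=\eta(N_i^2\gamma_i-l)$, $0\le l<N_i^2$. These functions are supported in $\operatorname{supp}\gamma_i$. At each point at most one of them lies in $(0,1)$, and $|\sum_la_{i,l}-N_i^2\gamma_i|\le1$. Replace $\gamma_i\,z_i\otimes z_i$ by
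\[
\sum_la_{i,l}\,\frac{z_i}{N_i}\otimes\frac{z_i}{N_i}.
\]
The index $i$ then adds at most $2|z_i|^2N_i^{-2}$ to the left-hand side of the desired inequality, and only on $\operatorname{supp}\gamma_i$. Choose $N_i$ so that this is at most $2^{-i-1}\delta$ there.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pert}}

Take $(a_j,z_j)_{j\ge1}$ from Lemma \ref{lem:dec}, and let $I_j$ be the time projection of $\operatorname{supp}a_j$. These compact sets form a locally finite family in $\Omega$. Inductively, let $(w_j,E_j)$ be given by Lemma \ref{lem:loc} for $(a_j,z_j)$, with a tolerance $\delta_j$ so small that
\[
\delta_j\Big(1+\sum_{i<j}\sup|w_i|\Big)\le2^{-j}\min_{I_j}\delta .
\]
Since $w_j$ vanishes outside $I_j$, we then have
\[
\sum_j\|w_j\|_1\le\delta,\qquad\sum_{i\ne j}\|w_i\otimes w_j\|_1\le2\delta\qquad\text{on }\Omega .
\]
Define the locally finite sums
\[
w=\sum_jw_j,\qquad E=\sum_jE_j-\sum_{i\ne j}w_i\otimes w_j+Q-\sum_ja_j\,z_j\otimes z_j .
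\]
Then $Lw+\cD(w\otimes w+E)=\cD Q$. Lemmas \ref{lem:loc} and \ref{lem:dec} give $\|w\|_1+\|E\|_1\lesssim\delta$, and
\[
\cE[w]=\sum_j\cE[w_j]+O(\delta),\qquad\sum_j\cE[a_jz_j]=\cE(Q)+O(\delta).
\]
Summing the energy bounds of Lemma \ref{lem:loc} gives the remaining inequalities with $C\delta$ in place of $\delta$. As $C$ does not depend on $Q$ or $\delta$, the proposition follows. \qed

\section{Proof of main results}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:h}]
We may assume that $\ve(t)\le\operatorname{dist}(t,\R\setminus\Omega)$. Start from Lemma \ref{lem:init} with $\ve/2$, and apply Proposition \ref{prop:iter} with $\ve_q=2^{-q-2}\ve$, $q\ge0$. The gaps $g_q$ decay geometrically, locally uniformly on $\Omega$. Hence $U_q$ converges in $C(I;H)$ for every compact $I\subset\Omega$. By admissibility and \eqref{eq:E}, $\|Q_q\|_1\to0$ locally uniformly. The limit $U$ solves $LU+\cD(U\otimes U)=0$ on $\Omega$, and satisfies $\cE[U]=e$ and $\|U-V\|_{H^{-1}}\le\ve$ there.

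Set $U=V$ outside $\Omega$. Then $U\in C([0,\infty);H^{-1})$, and $\cE[U]=e$ everywhere by \eqref{eq:h1}. In particular $\|U\|_2$ is continuous, so $U\in C([0,\infty);H)$.

It remains to check the equation across the boundary of $\Omega$. Let $\varphi\in H$ be smooth, and put
\[
f(t)=\int(U-V)\cdot\varphi,\qquad f_1(t)=\int\big(\bnu\Delta(U-V)-\cD(U\otimes U-M)\big)\cdot\varphi,
\]
where the second integral is a distributional pairing. The function $f$ is continuous, $f_1$ is locally bounded on $[0,\infty)$, and $f'=f_1$ on $\Omega$. Both functions vanish outside $\Omega$. So $f$ is locally Lipschitz on $[0,\infty)$, and $f'=0=f_1$ almost everywhere outside $\Omega$. Thus $L(U-V)+\cD(U\otimes U-M)=0$ on $(0,\infty)$, and $U$ is a weak solution.
\end{proof}

\subsection{Dissipative solutions and energy profiles}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Apply Theorem \ref{thm:h} with $M=V\otimes V$, taking $m=1$ for (i) and $m=2$ for (ii). The right-hand side of \eqref{eq:h2} equals $\limsup_{s\to t}\cE[V(s)]$. For $d\ge3$ this holds because $K=1$ and $\cE[V]$ is lower semicontinuous. For $d=2$ it holds because $V$ is continuous. We obtain one solution $U^1$.

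Suppose that $U^j$ has been constructed. For $t\in\Omega$ we have $\cE[U^j(t)]>\cE[V(t)]$, so $\|U^j-V\|_{H^{-1}}$ is positive and continuous on $\Omega$. Theorem \ref{thm:h} gives a solution $U^{j+1}$ with $\|U^{j+1}-V\|_{H^{-1}}\le\frac12\|U^j-V\|_{H^{-1}}$ on $\Omega$. The fields $U^j(t)$ are then pairwise distinct for each $t\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:NSE} and \ref{thm:MHD} and Corollary \ref{cor:2D}]
Let $V$ be a Leray--Hopf solution with datum $\Uin$, obtained as a limit of Galerkin approximations \cite{Hopf,ST}. By the energy identity and the Poincar\'e inequality, the approximations obey
\begin{equation}\label{eq:decay}
\|V(t)\|_2^2\le\exp(-2\nu t)\|\Uin\|_2^2,\qquad t\ge0,
\end{equation}
and this bound passes to the weak limit. For $d=2$, $V$ is the classical two-dimensional solution and belongs to $C([0,\infty);H)$. So \eqref{eq:profile} implies \eqref{eq:above} with $\Omega=(0,\infty)$, and Theorem \ref{thm:flex} applies. The corollary follows by taking $e(t)=\|\uin\|_2^2+t$.
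\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
(i) We may assume that $\Uin\ne0$. Let $V$ be as in \eqref{eq:decay}. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,T]$, $\chi=0$ on $[T+1,\infty)$, and $|\chi'|\le2$. Put
\[
M=\chi\,V\otimes V+|\chi'|\big(\cR V+|\cR V|\,\Id\big).
\]
Then $(\chi V,M)$ is a subsolution. For this subsolution and $m=1$, the right-hand side of \eqref{eq:h2} is at most $\exp(-2\nu t)\|\Uin\|_2^2$ for $t<T$, and it vanishes for $t>T+1$. On $[T,T+1]$ it is at most
\[
C\exp(-\nu T)\big(\|\Uin\|_2^2+\|\Uin\|_2\big),
\]
which is less than $\frac12\|\Uin\|_2^2$ for large $T$. Choose a continuous $e$ with $e(0)=\|\Uin\|_2^2$ that decreases strictly on $[0,T+2]$, vanishes on $[T+2,\infty)$, and exceeds $\max\{\exp(-2\nu t),\frac12\}\|\Uin\|_2^2$ on $(0,T+1]$. Now apply Theorem \ref{thm:h} with $\Omega=(0,T+2)$.

(ii) Assume (a). Then $M(0)=\Uin\otimes\Uin$, and $\overline\cE\le e<\tilde e$ on $\Omega=(0,\infty)$. Since $K=1$, Theorem \ref{thm:h} gives (b).

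Conversely, assume (b), and let $U^j$ be a weak solution with datum $\Uin$ and energy $e(t)+t/j$. By the equation, the $U^j$ are locally equi-Lipschitz in time with values in $H^{-s}$, for large $s$. Along a subsequence, $U^j\to V$ in $C_w([0,T];H)$ for every $T$, and $U^j\otimes U^j$ converges weakly-$*$ to a locally bounded measure-valued map $M$. We have $LV+\cD M=0$ and $\|V(t)\|_2^2\le e(t)$ for all $t$. For almost every $t$ we also have $M(t)\ge V(t)\otimes V(t)$ and $\int\tr M(t)=e(t)$. Redefining $M(t)=V(t)\otimes V(t)$ on the exceptional null set gives (a).
\end{proof}

\subsection{Weak-strong uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $w=U-V$, and put
\[
\eta(t)=\sup_{0<s\le t}\sqrt s\,\|V(s)\|_\infty,\qquad A(t)=\sup_{0<s\le t}\frac{\|w(s)\|_1}{\sqrt s},\qquad A_2(t)=\sup_{0\le s\le t}\|w(s)\|_2^2 .
\]
Integrating the equation for each Fourier coefficient, we find
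\[
w(t)=-\int_0^t\ee^{(t-s)\bnu\Delta}\cD(V\otimes w+w\otimes V+w\otimes w)(s)\d s .
\]
The stress in this formula is bounded in $L^1$, so $A$ is finite by Lemma \ref{lem:std}(a). More precisely, for $s\le t$ its $L^1$ norm is at most $2\eta(t)A(t)+A_2(t)$. The same lemma gives $A\le C(\eta A+A_2)$. Since $\eta(t)\to0$, it follows that $A(t)\le2CA_2(t)$ for small $t$.

By the assumption on the energies,
\[
\|w(t)\|_2^2=\|U(t)\|_2^2-\|V(t)\|_2^2-2\int w(t)\cdot V(t)\le2\|w(t)\|_1\|V(t)\|_\infty\le2\eta(t)A(t).
\]
Hence $A_2(t)\le4C\eta(t)A_2(t)$, and so $A_2(t)=0$ for small $t$.

Let $t_1>0$ be the largest time in $[0,T]$ such that $U=V$ on $[0,t_1]$; it exists by weak continuity. If $t_1<T$, then $V$ is bounded on $[t_1,T]$, and the same argument started at $t_1$ contradicts maximality.
\end{proof}

\section{Appendix}

We collect the standard estimates used above.

\begin{lemma}\label{lem:std}
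Let $\sigma\ge1$ be an integer. Call a function $\sigma$-oscillatory if it has period $2\pi/\sigma$ in each space variable.
\begin{itemize}
\item[(a)] For $t>0$, $\|\ee^{t\Delta}\P\div S\|_1\lesssim t^{-1/2}\ee^{-t/2}\|S\|_1$.
\item[(b)] Let $\mathcal T$ be a Fourier multiplier that annihilates constants and whose symbol is smooth and homogeneous of degree $-1$ on $\R^d\setminus\{0\}$. Let $1<p<d/(d-1)$. Then $\mathcal T$ and $\mathcal T\p_j$ are bounded on $L^p$. If $f$ is $\sigma$-oscillatory, then $\|\mathcal Tf\|_p\le C_{\mathcal T,p}\,\sigma^{-1}\|f\|_1$.
\item[(c)] If $f$ is Lipschitz and $g$ is $\sigma$-oscillatory, then $|\int fg-\int f\int g|\lesssim\sigma^{-1}\|\nabla f\|_\infty\|g\|_1$.
\item[(d)] $\|f\|_{H^{-1}}\lesssim\|f\|_1^{2/(d+2)}\|f\|_2^{d/(d+2)}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\le1$, (a) follows by periodizing the gradient of the Oseen kernel, which is $O((\sqrt t+|x|)^{-d-1})$; see \cite[Chapter 11]{LR}. For $t\ge1$ it follows from the Fourier series.

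In (b), the operator $\mathcal T\p_j$ is of Calder\'on--Zygmund type. The kernel of $\mathcal T$ is $O(|x|^{1-d})$ and so lies in $L^p$. The factor $\sigma^{-1}$ comes from $\mathcal T[f_0(\sigma\,\cdot)]=\sigma^{-1}(\mathcal Tf_0)(\sigma\,\cdot)$.

For (c), replace $f$ by its average on each period cell of $g$. For (d), optimize the bound $\|f\|_{H^{-1}}^2\lesssim N^d\|f\|_1^2+N^{-2}\|f\|_2^2$ over $N\ge1$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $A$ be a $C^1$ function on $\{l\in\R^2:|l|\ge1\}$ that vanishes for large $|l|$. Suppose that $|A(l)|+|l||\nabla A(l)|\le\alpha(|l|)|l|^{-2}$ with $\alpha$ non-increasing. Then, for $r\ge1$,
\[
\sum_{l\in\Z^2,\ |l|>2r}A(l)=\int_{|l|>r}A(l)\d l+O(\alpha(r)).
\]
\end{lemma}

\begin{proof}
The unit squares centered at the lattice points in the sum lie in $\{|l|>r\}$ and cover $\{|l|>3r\}$. The integral of $A$ over the square centered at $l$ differs from $A(l)$ by $O(\alpha(r)|l|^{-3})$, and these errors sum to $O(\alpha(r))$. The integral of $|A|$ over $\{r<|l|\le3r\}$ is also $O(\alpha(r))$.
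\end{proof}

\end{document}
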